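\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{dfn}[thm]{Definition}
\newenvironment{pf}[1][Proof]{\par\noindent{\it #1:} }{\hfill$\Box$\par\medskip}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\la}{\lambda}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Existence of Instantons of Asymptotically Minimal Charge\\ on Four-Manifolds}
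\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We show that, for an open dense set of metrics on a closed oriented four-manifold,
irreducible anti-self-dual $SU(2)$-connections exist in every charge
$k\ge\frac38b^++O\big((b^+)^{2/3}\big)$.
The coefficient $\frac38$ is optimal and replaces the coefficient $\frac43$ in
Taubes's existence theorem.
The proof reduces the obstruction to gluing to a problem in real polynomial interpolation.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and Results}

Let $X$ be a closed connected oriented smooth four-manifold with a Riemannian metric $g$.
Denote by $\cH_g^+$ the space of self-dual harmonic two-forms and by $b^+$ its dimension.
An {\it instanton of charge $k$} is a connection $A$ on the $SU(2)$-bundle $P\lra X$ with
$c_2(P)=k$ such that $F_A^+=0$.
It is {\it irreducible} if $\ad P$ has no nonzero parallel section.
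The moduli space of irreducible instantons of charge $k$ has expected dimension
\begin{equation}\label{dim_e}
8k-3(1-b_1+b^+).
\end{equation}
If $X$ is simply connected and $g$ is generic, this space is a manifold of the expected
dimension, by a theorem of Freed and Uhlenbeck; see \cite[Chapter~3]{FU} and
\cite[Section~4.3]{DK}.
In particular, it is empty if $k<\frac38(1+b^+)$.
The existence problem asks how far above this value $k$ must be for the moduli space
to be nonempty.
It is the four-dimensional analogue of the existence problem in Brill--Noether theory.

The general answer available so far is due to Taubes.
He treated the case $b^+=0$ in \cite{T1}.
In \cite{T2} he showed that a generic metric admits irreducible instantons whenever
$k\ge\max(\frac43b^+,1)$, with a slightly larger bound if $b^+=2$.
To our knowledge, the coefficient $\frac43$ has not been lowered in the literature for general $X$.
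On an algebraic surface, where $b^+=2p_g+1$, instantons correspond to stable bundles,
and algebraic constructions are given in \cite{G} and \cite{Art}.
For example, \cite{Art} produces unobstructed stable bundles for $k>3\max(1,p_g)$.
A nonzero Donaldson invariant also forces a moduli space to be nonempty.
In \cite{Br} this is used to find semistable bundles of small expected dimension
on surfaces of general type.
However, Donaldson invariants give no information if $b^+-b_1$ is even, or
if $X$ is a connected sum of two manifolds with $b^+>0$.

In this paper, we show that the dimension count \eqref{dim_e} gives the correct threshold
to leading order in $b^+$.
The existence statement requires no assumption on the topology of $X$.

\begin{thm}\label{main_thm}
Let $m$ be a positive integer such that
$$3b^+\le m(2m-1)(4m+5).$$
For every metric $g$ in an open dense subset of the space of smooth metrics on $X$,
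there exists an irreducible instanton of every charge $k\ge m^2(m+7)$.
\end{thm}

\begin{crl}\label{main_crl}
Suppose $b^+\ge1$.
For an open dense set of metrics on $X$, there exists an irreducible instanton of every charge
$$k\ge \tfrac38\,b^++26\,(b^+)^{2/3}.$$
If $X$ is simply connected and $g$ is generic, the least charge $k_{\min}$ of an irreducible
instanton satisfies
$$\tfrac38\,(b^++1)\le k_{\min}\le\tfrac38\,b^++26\,(b^+)^{2/3}.$$
\end{crl}

Thus, for a generic metric on a simply connected four-manifold with $b^+\ge1$, the moduli space
is nonempty as soon as its expected dimension is at least $208(b^+)^{2/3}$.
Theorem~\ref{main_thm} improves on the bound $\frac43b^+$ for all $b^+\ge226$.
The table compares the bounds for $m=3,5,10,20,100$.

\begin{center}
\begin{tabular}{||c|c|c|c|c|c||}
\hline\hline
$b^+$& 85& 375& 2,850& 22,100& 2,686,500\\
\hline
$\lceil 4b^+/3\rceil$& 114& 500& 3,800& 29,467& 3,582,000\\
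\hline
Theorem~\ref{main_thm}& 90& 300& 1,700& 10,800& 1,070,000\\
\hline
$\lceil 3(b^++1)/8\rceil$& 33& 141& 1,070& 8,288& 1,007,438\\
\hline\hline
\end{tabular}
\end{center}

The open dense set in Theorem~\ref{main_thm} is explicit.
It is described by the next theorem, which applies to any given metric.

\begin{thm}\label{jet_thm}
Let $g$ be a metric on $X$ and $m$ a positive integer.
Suppose there is a point $x_0\in X$ at which no nonzero element of $\cH^+_g$ has
vanishing $(2m-2)$-jet.
Then $(X,g)$ admits an irreducible instanton of every charge $k\ge m^2(m+7)$.
\end{thm}

We do not determine which charges occur between the two bounds of Corollary~\ref{main_crl},
and we make no claim that the exponent $\frac23$ is optimal.

\subsection{Summary}

As in \cite{T2}, we graft $k$ concentrated instantons of charge one onto the trivial connection.
Each has eight parameters: four for its center, one for its scale, and three for its
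gluing angle.
The obstruction to correcting the result to an instanton lies in a space of dimension $3b^+$.
Its leading term is an explicit function $\Phi$ of the $8k$ parameters, defined in
\eqref{Phi_e} below.
In Section~\ref{analysis_sec}, we show that a transverse zero of $\Phi$ gives an instanton.
This principle and the form of $\Phi$ are due to Taubes~\cite{T2} and Donaldson~\cite{D};
see also \cite[Chapters~7 and~8]{DK}.
We include a proof of the version we need.

The new step is to find a transverse real zero of $\Phi$ when $8k$ is only slightly larger
than $3b^+$, so that almost every parameter has to be used.
We place all the centers near $x_0$.
After rescaling, the harmonic forms become closed self-dual polynomial forms on $\R^4$ of degree
at most $2m-2$.
A second, anisotropic, rescaling decouples the equation $d\phi=0$ and leaves a problem about
arbitrary polynomials on $\R^3$.
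In Section~\ref{interp_sec}, we construct three finite subsets of $\R^3$.
The values of such polynomials on each subset satisfy a linear relation,
while the values together with certain first derivatives determine the polynomial.
The first property gives a zero of $\Phi$ and the second makes it transverse;
see Section~\ref{config_sec}.
The linear relations adapt the cubature formulas for symmetric polynomials of
Berens, Schmid, and Xu~\cite{BSX}.
The determinant argument behind the second property is in the spirit of
Draisma's tropical approach to secant varieties~\cite{Dr}.

In the appendix, we show that a generic metric satisfies the hypothesis of
Theorem~\ref{jet_thm} for the values of $m$ in Theorem~\ref{main_thm}.
The argument uses the duality between Runge approximation and unique continuation of
Lax~\cite{La} and Malgrange~\cite{M}.
Related genericity results for the zeros of a harmonic form are proved in \cite{Le} and \cite{H}.

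\subsection{Notation}

We identify $\fg=\mathfrak{su}(2)$ with the imaginary quaternions, and thus with $\R^3$.
We write $e_1,e_2,e_3$ for the standard basis and $v\cdot v'$ for the dot product,
extended complex-bilinearly to $\C^3$.
Let $\cC$ be the set of triples $\rho=(\rho_1,\rho_2,\rho_3)\in\fg^3$ that are positive multiples of
positively oriented orthonormal bases.
This is a four-manifold.
The common length of the vectors $\rho_s$ is denoted by $|\rho|$.

The self-dual two-forms on $\R^4$ are spanned by
\begin{equation}\label{om_e}
\omega_1=dx_{12}+dx_{34},\qquad \omega_2=dx_{13}+dx_{42},\qquad \omega_3=dx_{14}+dx_{23},
\end{equation}
where $dx_{ij}=dx_i\wedge dx_j$.
We identify $\phi=\sum\phi_s\omega_s$ with the map $(\phi_1,\phi_2,\phi_3)$ into $\R^3$.
A {\it framed} open subset of $X$ is an open set $\cO$ with a positively oriented orthonormal coframe.
Substituting the coframe for the forms $dx_i$ in \eqref{om_e}, we likewise identify
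self-dual forms on $\cO$ with maps $\cO\lra\R^3$.

Let $\cO$ be a four-manifold and $W$ a finite-dimensional space of smooth maps $\cO\lra\R^3$.
A {\it $k$-configuration} is an element $\theta=(p^i,\rho^i)_{i=1}^k$ of $(\cO\times\cC)^k$.
We call $p^i$ its {\it centers} and $\rho^i$ its {\it weights}.
Define
\begin{equation}\label{Phi_e}
\Phi_W\colon(\cO\times\cC)^k\lra\Hom(W,\fg),\qquad
\Phi_W(\theta)\phi=\sum_{i=1}^k\sum_{s=1}^3\phi_s(p^i)\rho^i_s .
\end{equation}

\begin{dfn}
A configuration $\theta$ is \underline{$W$-balanced} if its centers are distinct,
$\Phi_W(\theta)=0$, and the differential of $\Phi_W$ at $\theta$ is surjective.
\end{dfn}

Finally, $\cP_n$ denotes the space of closed self-dual two-forms on $\R^4$ whose coefficients are
polynomials of degree at most $n$.
Spaces of metrics carry the $C^\infty$-topology.

\section{Analysis}\label{analysis_sec}

\subsection{The Approximate Solutions}

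This section is devoted to the following form of the gluing theorem of \cite{T2} and \cite{D}.

\begin{thm}\label{glue_thm}
If a framed open subset of $(X,g)$ carries an $\cH_g^+$-balanced $k$-configuration, with $k\ge1$,
then $(X,g)$ admits an irreducible instanton of charge $k$.
\end{thm}

Write $\Phi=\Phi_{\cH^+_g}$.
Choose a small closed disk $K$ of dimension $3b^+$ through the given configuration such that
$\Phi$ maps $K$ diffeomorphically onto a closed ball centered at $0$ in $\Hom(\cH^+_g,\fg)$.
Fix $r_0>0$ so that, for every $\theta\in K$, the geodesic balls of radius $3r_0$ about the centers
are embedded and disjoint.
On each ball we use the normal coordinates $x$ determined by the coframe at its center.
In this section, $\omega_s$ denotes the constant form \eqref{om_e} in these coordinates.

For $\rho\in\cC$, put
\begin{equation}\label{bpst_e}
A_\rho=-\frac{1}{|x|^2\big(|\rho|+|x|^2\big)}\sum_{s=1}^3\rho_s\,\iota_x\omega_s ,
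\end{equation}
where $\iota_x$ is contraction with the radial vector field $\sum x_j\partial_j$.
This is the standard instanton of charge one in a singular gauge.
Indeed, in quaternionic notation $\im(x\,d\bar x)=-\sum e_s\,\iota_x\omega_s$.
Thus, if $\rho=\mu^2(e_1,e_2,e_3)$, the gauge transformation $x/|x|$ takes $A_\rho$ to the smooth form
$$\frac{\im(\bar x\,dx)}{\mu^2+|x|^2},\qquad\text{which has anti-self-dual curvature}\qquad
\frac{\mu^2\,d\bar x\wedge dx}{(\mu^2+|x|^2)^2}.$$
We call this the {\it regular gauge}.
Any other $A_\rho$ is the conjugate of one of these by a constant element of $SU(2)$.

Fix a smooth function $\beta$ equal to $1$ on $[0,r_0]$ and to $0$ on $[2r_0,\infty)$.
For $\theta\in K$ and small $\la>0$, let $A=A_{\theta,\la}$ be the $\fg$-valued one-form which equals
$\beta(|x|)A_{\la^2\rho^i}$ on the punctured ball about $p^i$ and vanishes outside these balls.
By means of the regular gauges, $A$ extends to a smooth connection on a bundle $P$ with $c_2(P)=k$.
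Away from the centers, we keep the original trivialization of $P$.

Let $r$ be the distance to the nearest center and $\hat r=\la+r$.
Throughout this section, $C$ denotes constants independent of $\theta\in K$ and of small $\la$.
The explicit formulas give the following.
\begin{itemize}
\item[(A1)] $|A|\le C\la^2r^{-3}$ away from the centers.
\item[(A2)] $|F_A^+|\le C\la^2\hat r^{-2}$.
\item[(A3)] There is $c>0$ such that, for every $y\in X$, the bundle $P$ has a trivialization over
the ball of radius $c\hat r(y)$ about $y$ in which $|A|\le C\hat r^{-1}$ and $|\nabla A|\le C\hat r^{-2}$.
\end{itemize}
For (A2), note that $|F_A|\le C\la^2\hat r^{-4}$.
On $\{r\le r_0\}$ the curvature is anti-self-dual for the Euclidean metric,
which differs from $g$ by $O(r^2)$.
For (A3), use the regular gauge if $r(y)\le\la$ and the original trivialization otherwise.

\subsection{The Linear Estimate}

Let $L=d_A^+d_A^*$, acting on self-dual two-forms with values in $\ad P$.
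The Weitzenb\"ock formula for $L$ involves only the curvature of $g$ and $F_A^+$;
see \cite[Chapter~6]{FU}.
Thus, by (A2),
\begin{equation}\label{weitz_e}
2L=\nabla_A^*\nabla_A+\mathcal R,\qquad |\mathcal R|\le C.
\end{equation}
Fix a smooth function $\chi_0$ equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$,
and put $\chi=\chi_0(r/\sqrt\la)$.
Let $\{\xi_\alpha\}$ be an $L^2$-orthonormal basis of $\cH^+_g\otimes\fg$.
Each $\chi\xi_\alpha$ is a smooth form with values in $\ad P$. Define
$$\Pi u=\sum_\alpha\langle u,\chi\xi_\alpha\rangle_{L^2}\,\chi\xi_\alpha,\qquad
\|u\|=\sup_X\big(|u|+\hat r|\nabla_Au|\big),\qquad \|f\|'=\sup_X\hat r^2|f|.$$

\begin{lmm}\label{linear_lmm}
If $\la$ is sufficiently small, $L+\Pi\colon W^{2,p}\lra L^p$ is invertible for all
$p\in(1,\infty)$ and $\theta\in K$. For every continuous $f$,
$$\big\|(L+\Pi)^{-1}f\big\|\le C\la^{-1/2}\|f\|'.$$
\end{lmm}

\begin{pf}
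(1) We first show that, for small $\la$,
\begin{equation}\label{coerc_e}
\|u\|_{L^2}^2\le C\big\langle(L+\Pi)u,u\big\rangle_{L^2}
=C\Big(\|d_A^*u\|_{L^2}^2+\sum_\alpha\langle u,\chi\xi_\alpha\rangle_{L^2}^2\Big).
\end{equation}
Otherwise, there are $\la_j\to0$, $\theta_j\to\theta$, and $u_j$ with $\|u_j\|_{L^2}=1$ for which
the expression in parentheses tends to $0$.
By \eqref{weitz_e}, $\nabla_Au_j$ is bounded in $L^2$.
By the Kato and Sobolev inequalities, $u_j$ is bounded in $L^4$.
By (A1), a subsequence converges weakly in $W^{1,2}_{\rm loc}$ away from the centers of $\theta$
to a $\fg$-valued self-dual form $u$.
The $L^4$-bound implies that $u\in L^4(X)$ and that $u_j\to u$ in $L^2(X)$.
Thus $\|u\|_{L^2}=1$, $u$ is orthogonal to $\cH^+_g\otimes\fg$, and $d^*u=0$ away from the centers.
A point can be cut off by functions whose differentials tend to zero in $L^{4/3}$.
Hence $d^*u=0$ on all of $X$, so that $u\in\cH^+_g\otimes\fg$.
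This contradiction proves \eqref{coerc_e}.
Since $L$ is elliptic and self-adjoint and $\Pi$ is smoothing of finite rank, $L+\Pi$ is invertible.

(2) Let $u=(L+\Pi)^{-1}f$.
By \eqref{coerc_e}, $\|u\|_{L^2}\le C\|f\|_{L^2}$.
By \eqref{weitz_e} and Kato's inequality,
$$d^*d|u|\le C\big(|u|+|f|+\|u\|_{L^2}\big)$$
in the weak sense.
Since $\frac83>\frac12\dim X$, the supremum estimate for subsolutions \cite[Theorem~8.17]{GT} gives
$$\sup|u|\le C\|f\|_{L^{8/3}}\le C\|\hat r^{-2}\|_{L^{8/3}}\|f\|'\le C\la^{-1/2}\|f\|'.$$

(3) Rescale the ball of (A3) to unit size.
The operator $\nabla_A^*\nabla_A$ then has uniformly bounded coefficients and scalar principal part.
The interior $W^{2,p}$-estimate with $p>4$ gives
$$\hat r(y)|\nabla_Au|(y)\le C\sup_X\big(|u|+\hat r^2|\nabla_A^*\nabla_Au|\big)
\le C\big(\sup|u|+\|f\|'\big).$$
Together with (2), this proves the lemma.
\end{pf}

\begin{crl}\label{nonlin_crl}
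For all sufficiently small $\la$ and all $\theta\in K$, there is a smooth one-form
$a=a_{\theta,\la}$ with values in $\ad P$ such that
$$|a|\le C\la^{3/2}\hat r^{-1}\qquad\text{and}\qquad
F^+_{A+a}\in\mathrm{Span}\{\chi\xi_\alpha\}.$$
For fixed $\la$, the form $a$ depends continuously on $\theta$ in the $C^0$-topology.
\end{crl}

\begin{pf}
Consider the map
$$u\lra-(L+\Pi)^{-1}\big(F_A^++(d_A^*u\wedge d_A^*u)^+\big)$$
on $C^1$-sections.
We have $\|F_A^+\|'\le C\la^2$ by (A2), and $\|d_A^*u\wedge d_A^*v\|'\le C\|u\|\|v\|$.
By Lemma~\ref{linear_lmm}, for a large constant $C_1$ and small $\la$ this map preserves the ball
$\{\|u\|\le C_1\la^{3/2}\}$ and has Lipschitz constant $O(\la)$ on it.
Its fixed point $u$ is smooth by elliptic regularity.
With $a=d_A^*u$,
$$F^+_{A+a}=F_A^++Lu+(a\wedge a)^+=-\Pi u.$$
For fixed $\la$, the connections $A_{\theta,\la}$ form a smooth family over the disk $K$,
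so we can view them on one bundle.
The fixed points are then bounded in $W^{2,p}$ with $p>4$, and so precompact in $C^1$.
Any limit of them along a sequence $\theta_j\to\theta$ is the unique fixed point for $\theta$.
This proves continuity.
\end{pf}

\subsection{The Obstruction Map}

Let $B=A+a$. Define a continuous map
$$\Psi_\la\colon K\lra\Hom(\cH^+_g,\fg),\qquad \Psi_\la(\theta)\phi=\int_X\chi F_B\wedge\phi .$$
If $\Psi_\la(\theta)=0$, then $F_B^+$ is orthogonal to all the forms $\chi\xi_\alpha$.
By Corollary~\ref{nonlin_crl}, $B$ is then an instanton.

\begin{lmm}\label{obs_lmm}
$\big|\Psi_\la-2\pi^2\la^2\Phi\big|\le C\la^{5/2}$ on $K$.
\end{lmm}

\begin{pf}
Since $\phi$ is closed,
$$\Psi_\la(\theta)\phi=-\int d\chi\wedge A\wedge\phi-\int d\chi\wedge a\wedge\phi
+\int\chi B\wedge B\wedge\phi .$$
By (A1) and Corollary~\ref{nonlin_crl},
$$\int_{r\ge\sqrt\la}|B|^2\le C\int_{r\ge\sqrt\la}\big(\la^4r^{-6}+\la^3r^{-2}\big)\le C\la^3.$$
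The support of $d\chi$ consists of $k$ annuli of volume $O(\la^2)$,
on which $|d\chi|\le C\la^{-1/2}$ and $|a|\le C\la$.
Thus the second integral is $O(\la^{5/2})$.
On the annulus about $p^i$,
$$A=-\la^2|x|^{-4}\sum_s\rho^i_s\,\iota_x\omega_s+O(\la^{3/2}),\qquad
\phi=\sum_s\phi_s(p^i)\omega_s+O(\la^{1/2}),$$
and $|A|\le C\la^{1/2}$.
Since $d\iota_x\omega_s=2\omega_s$, Stokes' theorem gives
$$\int_{|x|=R}|x|^{-4}\,\iota_x\omega_s\wedge\omega_t=2\pi^2\delta_{st}\qquad\forall\,R>0.$$
This annulus therefore contributes $2\pi^2\la^2\sum_s\phi_s(p^i)\rho^i_s+O(\la^{5/2})$ to
the first term.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{glue_thm}]
By Lemma~\ref{obs_lmm}, for small $\la$ the map
$$v\lra v-(2\pi^2\la^2)^{-1}\Psi_\la\big((\Phi|_K)^{-1}v\big)$$
takes the ball $\Phi(K)$ into itself.
By Brouwer's theorem it has a fixed point.
Thus $\Psi_\la$ has a zero, and we obtain an instanton $B_\la$ of charge $k$.

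Pass to the regular gauge on the ball of radius $\la$ about $p^1$, and rescale this ball to unit size.
The rescaled form $a$ is $O(\la^{3/2})$.
Hence any sequence $\la\to0$ has a subsequence along which $B_\la$ converges uniformly to
a standard instanton on the unit ball.
Parallel sections of $\ad P$ of unit length would be bounded in $C^1$, and would subconverge to
a nonzero parallel section for the limit.
No such section exists, because the values of the curvature of the standard instanton span $\fg$.
Thus $B_\la$ is irreducible for all small $\la$.
\end{pf}

\section{Interpolation}\label{interp_sec}

\subsection{A Cubature Identity}

Fix $m\ge1$. The goal of this section is the following proposition.

\begin{prp}\label{sets_prp}
There exist disjoint sets $B_1,B_2,B_3\subset\R^3$, each of cardinality $2\binom{m+2}{3}$,
and nonzero real numbers $c(p)$ for $p\in B_1\cup B_2\cup B_3$, with the following properties.
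For $a=1,2,3$ and every polynomial $F$ on $\R^3$ of degree at most $2m-2$,
\begin{itemize}
\item[\rm(B1)] $\sum_{p\in B_a}c(p)F(p)=0$;
\item[\rm(B2)] if $F$ and $dF$ vanish on $B_a$, then $F=0$;
\item[\rm(B3)] if $F$ vanishes on $B_1\cup B_2\cup B_3$ and $\partial_3F$ vanishes on $B_a$, then $F=0$.
\end{itemize}
\end{prp}

Let $\cJ$ be the set of integer triples $J=(j_1,j_2,j_3)$ with $m+1\ge j_1>j_2>j_3\ge0$.
It has $\binom{m+2}{3}$ elements.
Let
$$\sigma(t_1,t_2,t_3)=\big(t_1+t_2+t_3,\ t_1t_2+t_1t_3+t_2t_3,\ t_1t_2t_3\big).$$
For a real number $T>1$ and $J\in\cJ$, put
$$t_J^\pm=\pm\big(T^{j_1},T^{j_2},T^{j_3}\big),\qquad p_J^\pm=\sigma(t_J^\pm)\in\R^3.$$

\begin{lmm}\label{cub_lmm}
There are nonzero real numbers $c_J^\pm$ such that
$$\sum_{J\in\cJ}\big(c_J^+F(p_J^+)+c_J^-F(p_J^-)\big)=0$$
for every polynomial $F$ of degree at most $2m-2$.
\end{lmm}

\begin{pf}
Let $Q^\pm=\{\pm T^j:0\le j\le m+1\}$, and let $R$ be the monic polynomial of degree $2m+4$ with
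roots $Q^+\cup Q^-$.
For a polynomial $h$ in one variable, put
$$\ell^\pm(h)=\sum_{t\in Q^\pm}\frac{h(t)}{R'(t)}.$$
If $\deg h\le2m+2$, the residues of $h/R$ sum to zero, and so $\ell^+(h)=-\ell^-(h)$.
Let $V(t)=\prod_{i<j}(t_i-t_j)$.
The polynomial $H=(F\circ\sigma)V^2$ has degree at most $2m+2$ in each of $t_1,t_2,t_3$.
Applying the previous identity in each variable, we obtain
$$(\ell^+\otimes\ell^+\otimes\ell^+)H+(\ell^-\otimes\ell^-\otimes\ell^-)H=0.$$
Since $H$ is symmetric and vanishes when two variables agree, this is the required identity.
The coefficient $c_J^\pm$ is the value of $6V(t)^2/\big(R'(t_1)R'(t_2)R'(t_3)\big)$ at $t=t_J^\pm$.
\end{pf}

\subsection{Reduction to Multilinear Polynomials}

On $(\R^*)^3\subset\R^3$, we use the coordinates
$$y_1=x_1,\qquad y_2=x_2/x_1,\qquad y_3=x_3/x_2,$$
and the vector fields $E_s=y_s\,\partial/\partial y_s$.
Note that $E_3=x_3\,\partial/\partial x_3$.
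Let $M$ be the eight-dimensional space spanned by the monomials $y^\delta$ with $\delta\in\{0,1\}^3$.

A {\it condition} is a pair $(z,D)$, where $z\in(\R^*)^3$ and $D\in\{1,E_1,E_2,E_3\}$.
It defines the functional that takes a function $h$ to the value of $Dh$ at the point with
$y$-coordinates $z$.
We call a list of eight conditions {\it admissible} if
\begin{itemize}
\item the eight functionals are linearly independent on $M$, and
\item the list contains $(z,1)$ whenever it contains $(z,E_s)$ for some $s$.
\end{itemize}

\begin{lmm}\label{trop_lmm}
Let $(z_i,D_i)$, $i=1,\ldots,8$, be an admissible list.
For each $i$, $J\in\cJ$, and $T>1$, let $q_{i,J}\in(\R^*)^3$ be a point such that
$$\lim_{T\to\infty}T^{-j_s}y_s(q_{i,J})=z_{i,s},\qquad s=1,2,3.$$
If $T$ is sufficiently large, the only polynomial $F(x)$ of degree at most $2m-1$ with
$(D_iF)(q_{i,J})=0$ for all $i$ and $J$ is zero.
\end{lmm}

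\begin{pf}
(1) For $I\in\cJ$, let $I'=I-(2,1,0)$.
The triples $I'$ are precisely the weakly decreasing triples with entries in $\{0,\ldots,m-1\}$.
A monomial $x^\alpha$ equals $y^\gamma$, where
$$\gamma=(\alpha_1+\alpha_2+\alpha_3,\ \alpha_2+\alpha_3,\ \alpha_3).$$
If its degree is at most $2m-1$, then $2m-1\ge\gamma_1\ge\gamma_2\ge\gamma_3\ge0$.
Thus $\gamma=2I'+\delta$ for some $I\in\cJ$ and $\delta\in\{0,1\}^3$.
It is therefore enough to show that the square matrix
$$N_{(J,i),(I,\delta)}=\big(D_iy^{2I'+\delta}\big)(q_{i,J})$$
of size $8|\cJ|$ is invertible for large $T$.

(2) Monomials are eigenfunctions of the operators $D_i$. Hence, as $T\to\infty$,
$$N_{(J,i),(I,\delta)}=T^{J\cdot(2I'+\delta)}\big(N^I_{i,\delta}+o(1)\big),\qquad
\text{where}\quad N^I_{i,\delta}=\big(D_iy^{2I'+\delta}\big)\big|_{y=z_i}.$$
Each $8\times8$ matrix $N^I$ is invertible.
Indeed, suppose $h\in M$ and the eight functionals vanish on $y^{2I'}h$.
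By the Leibniz rule and the second part of admissibility, they vanish on $h$.
Thus $h=0$.

(3) Put $\kappa(v)=\sum_s(v_s^2+\frac12v_s)$ for $v\in\R^3$.
Multiply the row $(J,i)$ of $N$ by $T^{-\kappa(J')}$ and the column $(I,\delta)$ by
$T^{\kappa(I')-I\cdot(2I'+\delta)}$.
With $v=J-I=J'-I'$, the exponent of $T$ in the corresponding entry becomes
$$v\cdot(2I'+\delta)-\kappa(I'+v)+\kappa(I')
=\sum_{s=1}^3\Big(\big(\delta_s-\tfrac12\big)v_s-v_s^2\Big).$$
Since $v$ is an integer vector, this number is zero if $J=I$ and negative otherwise.
Thus the rescaled matrix converges to the block-diagonal matrix with the invertible blocks $N^I$.
\end{pf}

\subsection{Proof of Proposition~\ref{sets_prp}}

(1) Given $\tau^1,\tau^2,\tau^3\in(\R^*)^3$ and $a\in\{1,2,3\}$, consider the two lists
\begin{gather}
(\pm\tau^a,1),\quad(\pm\tau^a,E_1),\quad(\pm\tau^a,E_2),\quad(\pm\tau^a,E_3);\label{list1_e}\\
(\pm\tau^1,1),\quad(\pm\tau^2,1),\quad(\pm\tau^3,1),\quad(\pm\tau^a,E_3).\label{list2_e}
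\end{gather}
We claim that all six lists are admissible for a general choice of $\tau^1,\tau^2,\tau^3$.
The involution $y\to-y$ preserves each $E_s$ and splits $M$ into the eigenspaces
$$M^+=\mathrm{Span}\{1,\,y_1y_2,\,y_1y_3,\,y_2y_3\},\qquad
M^-=\mathrm{Span}\{y_1,\,y_2,\,y_3,\,y_1y_2y_3\}.$$
Thus a list above is independent on $M$ if and only if its four conditions with the plus sign
are independent on each of $M^+$ and $M^-$.

For \eqref{list1_e}, these four conditions take the values
$(\tau^a)^\delta(1,\delta_1,\delta_2,\delta_3)$ on $y^\delta$.
They are independent because the four exponents $\delta$ in each of $M^\pm$ are affinely independent.
In particular, $(\tau^a,1)$ and $(\tau^a,E_3)$ cut out a two-dimensional space of polynomials in
each of $M^\pm$.
Evaluations at two general points are independent on such a space.
Thus each of the determinants arising from \eqref{list2_e} is a nonzero polynomial in
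$(\tau^1,\tau^2,\tau^3)$.
We fix a real triple at which none of them vanishes and for which the six points $\pm\tau^a$
are distinct.

(2) Let $L_a$ be the linear map
$$L_a(x)=\big(\tau^a_1x_1,\ \tau^a_1\tau^a_2x_2,\ \tau^a_1\tau^a_2\tau^a_3x_3\big).$$
It multiplies $y_s$ by $\tau^a_s$. Put
$$B_a=\big\{L_ap_J^+,\ L_ap_J^-:J\in\cJ\big\},\qquad c(L_ap_J^\pm)=c_J^\pm.$$
Since $j_1>j_2>j_3$, the dominant terms in the three components of $\sigma(t_J^\pm)$ are
$t_1$, $t_1t_2$, and $t_1t_2t_3$. Therefore
$$\lim_{T\to\infty}T^{-j_s}y_s\big(L_ap_J^\pm\big)=\pm\tau^a_s .$$
It follows that all the points $L_ap_J^\pm$ are distinct if $T$ is large.
Property (B1) is Lemma~\ref{cub_lmm} applied to $F\circ L_a$.
For large $T$, properties (B2) and (B3) follow from Lemma~\ref{trop_lmm}, applied to the lists
\eqref{list1_e} and \eqref{list2_e}, respectively. \hfill$\Box$

\section{Balanced Configurations}\label{config_sec}

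\subsection{The Model Space}

Throughout this section, $n=2m-2$ and $w=x_3+ix_4$.
Let $\cW_n$ be the space of polynomial maps $\phi\colon\R^4\lra\R^3$ of degree at most $n$ such that
$$h\equiv\phi_1\in\R[x_1,x_2]\qquad\text{and}\qquad f\equiv\phi_2-i\phi_3\in\C[x_1,x_2,w].$$
The polynomial $f$ is determined by its restriction to $\R^3=\{x_4=0\}$.

The map $\rho\to\nu=\rho_2+i\rho_3$ is a diffeomorphism from $\cC$ onto the cone
$$\{\nu\in\C^3:\nu\ne0,\ \nu\cdot\nu=0\}.$$
Multiplying $\nu$ by $\gamma\in\C^*$ multiplies $\rho_1$ by $|\gamma|$.
In this notation,
\begin{equation}\label{model_e}
\Phi_{\cW_n}(\theta)\phi=\sum_i\Big(h(p^i)\rho_1^i+\re\big(f(p^i)\nu^i\big)\Big).
\end{equation}

\begin{prp}\label{model_prp}
There exists a $\cW_n$-balanced $k$-configuration with $k=m^2(m+7)$.
\end{prp}

\begin{pf}
(1) Let $\zeta=e^{2\pi i/3}$ and
$$\nu_1=\zeta(e_2+ie_3),\qquad\nu_2=\zeta^2(e_3+ie_1),\qquad\nu_3=e_1+ie_2.$$
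Then
\begin{equation}\label{gram_e}
\nu_a\cdot\nu_a=0,\qquad\nu_1\cdot\nu_2=i,\qquad\nu_1\cdot\nu_3=i\zeta,\qquad
\nu_2\cdot\nu_3=i\zeta^2.
\end{equation}
The Gram determinant is nonzero, so $\nu_1,\nu_2,\nu_3$ is a basis of $\C^3$.

Let $B_a\subset\R^3$ and $c(p)$ be as in Proposition~\ref{sets_prp}.
At each $p\in B_a$, place a center with the weight given by $\nu=c(p)\nu_a$.
This weight has $\rho_1=|c(p)|e_a$.
We call these $m(m+1)(m+2)$ centers {\it principal}.
By (B1), their total contribution to \eqref{model_e} does not involve $f$. It equals
$$\Lambda(h)=\sum_{a=1}^3\sum_{p\in B_a}|c(p)|h(p)e_a .$$

(2) We next cancel $\Lambda$.
The space of real polynomials in $(x_1,x_2)$ of degree at most $n$ has dimension $N=m(2m-1)$.
Choose $z_1,\ldots,z_N\in\R^2$ so that the evaluations at these points form a basis of its dual,
and still form a basis when any one of them is replaced by $e_1\cdot\Lambda$.
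This is possible because the evaluations span the dual and $e_1\cdot\Lambda(1)>0$,
so that each of these $N+1$ conditions is nonempty and Zariski open.
Then
$$\Lambda(h)=\sum_{l=1}^Nh(z_l)v_l,\qquad\text{with}\quad v_l\in\fg-\{0\}.$$
At each point $(z_l,0,1)\in\R^4$, place two {\it auxiliary} centers with weights
\begin{equation}\label{aux_e}
(\rho_1,\rho_2,\rho_3)\quad\text{and}\quad(\rho_1,-\rho_2,-\rho_3),
\end{equation}
where $\rho\in\cC$ is any element with $\rho_1=-\frac12v_l$.
This pair contributes $-h(z_l)v_l$ to \eqref{model_e}.
We have thus obtained a zero $\theta$ of $\Phi_{\cW_n}$ with
$$k=m(m+1)(m+2)+2m(2m-1)=m^2(m+7).$$

(3) We show that the differential of $\Phi_{\cW_n}$ at $\theta$ is surjective even if
the positions of the auxiliary centers are held fixed.
A linear functional on $\Hom(\cW_n,\fg)$ is a pair of polynomial maps
$$H\in\R[x_1,x_2]^3,\qquad F\in\C[x_1,x_2,w]^3,$$
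of degree at most $n$. Its composition with $\Phi_{\cW_n}$ is
\begin{equation}\label{pair_e}
\sum_i\Big(H(p^i)\cdot\rho_1^i+\re\big(F(p^i)\cdot\nu^i\big)\Big).
\end{equation}
Suppose that the derivative of \eqref{pair_e} at $\theta$ vanishes in all the allowed directions.
We need to show that $H=0$ and $F=0$.

Vary the $l$th auxiliary pair through weights of the form \eqref{aux_e}.
Its contribution to \eqref{pair_e} is $2H(z_l)\cdot\rho_1$, and $\rho\to\rho_1$ is a submersion.
Thus $H(z_l)=0$ for all $l$, and so $H=0$.

Let $p\in B_a$ and put $F_a=\nu_a\cdot F$.
The tangent space to the cone at $c(p)\nu_a$ is the complex plane $\{v:v\cdot\nu_a=0\}$.
Varying the weight at $p$, we find that $F(p)\cdot v=0$ for all $v$ in this plane. Hence
\begin{equation}\label{cond1_e}
F(p)\in\C\nu_a,\qquad\text{and in particular}\qquad F_a(p)=0 .
\end{equation}
Varying the center $p$, we find that all four partial derivatives of $\re F_a$ vanish at $p$.
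Since $\partial_4F_a=i\partial_3F_a$, this means that
\begin{equation}\label{cond2_e}
\partial_s\re F_a(p)=0\quad\text{for }s=1,2,3,\qquad\text{and}\qquad\partial_3\im F_a(p)=0.
\end{equation}

We now restrict all polynomials to $\R^3$.
By \eqref{cond1_e}, \eqref{cond2_e}, and (B2), $\re F_a=0$ for $a=1,2,3$.
If $p\in B_a$, write $F(p)=\gamma\nu_a$.
Then $\re(\gamma\,\nu_a\cdot\nu_{a'})=0$ for both indices $a'\ne a$.
By \eqref{gram_e}, the two numbers $\nu_a\cdot\nu_{a'}$ are linearly independent over $\R$.
Thus $\gamma=0$, and $F$ vanishes on $B_1\cup B_2\cup B_3$.
By \eqref{cond2_e} and (B3), $\im F_a=0$ for $a=1,2,3$.
Since the vectors $\nu_a$ form a basis, $F=0$.

(4) The only coinciding centers of $\theta$ are the two members of each auxiliary pair.
Separate them slightly.
By (3) and the Implicit Function Theorem, a small change in the other variables restores
the equation $\Phi_{\cW_n}=0$.
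The resulting configuration is $\cW_n$-balanced.
\end{pf}

\subsection{Closed Polynomial Forms}

\begin{lmm}\label{stab_lmm}
Suppose there is a $W$-balanced $k$-configuration $\theta$.
\begin{itemize}
\item[\rm(1)] The configuration $\theta$ is $W'$-balanced for every subspace $W'\subset W$.
\item[\rm(2)] If the spaces $W_j$ have bases that converge to a basis of $W$ in $C^1$ near
the centers of $\theta$, there is a $W_j$-balanced $k$-configuration for all large $j$.
\item[\rm(3)] There is a $W$-balanced $k'$-configuration for every $k'\ge k$.
\end{itemize}
\end{lmm}

\begin{pf}
The first claim holds because $\Hom(W,\fg)\lra\Hom(W',\fg)$ is onto.
The second holds because a transverse zero persists under $C^1$-small perturbations of a map.
For the third, add a new center, distinct from the others, with a very small weight.
This changes $\Phi_W$ by a small constant, which can be cancelled by a small change in $\theta$.
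The differential remains surjective. The claim follows by induction.
\end{pf}

\begin{crl}\label{poly_crl}
There exists a $\cP_n$-balanced $k$-configuration for every $k\ge m^2(m+7)$.
\end{crl}

\begin{pf}
The form $\phi=\sum\phi_s\omega_s$ is closed if and only if
\begin{equation}\label{closed_e}
\begin{aligned}
\partial_3\phi_1&=\partial_2\phi_2-\partial_1\phi_3,&\qquad
\partial_3\phi_2+\partial_4\phi_3&=-\partial_2\phi_1,\\
\partial_4\phi_1&=\partial_1\phi_2+\partial_2\phi_3,&\qquad
\partial_4\phi_2-\partial_3\phi_3&=-\partial_1\phi_1.
\end{aligned}
\end{equation}
For $\epsilon>0$, let $S_\epsilon(x)=(x_1,x_2,\epsilon x_3,\epsilon x_4)$ and
$\cP_n^\epsilon=\{\phi\circ S_\epsilon:\phi\in\cP_n\}$.
Here $\phi$ is composed with $S_\epsilon$ as a map into $\R^3$; it is not pulled back as a form.
The elements of $\cP^\epsilon_n$ satisfy \eqref{closed_e} with the right-hand sides multiplied
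by~$\epsilon$.

The spaces $\cP_n^\epsilon$ lie in a Grassmannian of subspaces of the space of polynomial maps
of degree at most $n$.
Along some sequence $\epsilon\to0$, they converge to a subspace $W'$.
The left-hand sides of \eqref{closed_e} vanish on $W'$.
This says that $\phi_1$ is independent of $(x_3,x_4)$ and that
$(\partial_3+i\partial_4)(\phi_2-i\phi_3)=0$.
Thus $W'\subset\cW_n$.
By Proposition~\ref{model_prp} and Lemma~\ref{stab_lmm}, for some $\epsilon>0$ there is
a $\cP^\epsilon_n$-balanced $k$-configuration $(p^i,\rho^i)$.
The configuration $(S_\epsilon p^i,\rho^i)$ is then $\cP_n$-balanced.
\end{pf}

\subsection{Proofs of the Main Results}

\begin{pf}[Proof of Theorem~\ref{jet_thm}]
Let $\cO$ be a normal coordinate ball about $x_0$, framed by a coframe that equals
$(dx_1,\ldots,dx_4)$ at $x_0$.
The lowest-order term in the Taylor expansion of a nonzero $\phi\in\cH^+_g$ is closed and
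is self-dual for the Euclidean metric.
By assumption, it has degree at most $n$, and so it lies in $\cP_n$.

Choose a basis $\{\phi^\alpha\}$ of $\cH^+_g$ adapted to the filtration by order of vanishing at $x_0$.
The lowest-order terms $\bar\phi^\alpha$, of degrees $j_\alpha$, are then linearly independent.
As maps into $\R^3$,
$$\epsilon^{-j_\alpha}\phi^\alpha(\epsilon x)\lra\bar\phi^\alpha(x)\qquad\text{as }\epsilon\to0,$$
in $C^1$ on compact sets.
Let $k\ge m^2(m+7)$.
By Corollary~\ref{poly_crl} and Lemma~\ref{stab_lmm}, for small $\epsilon$ there is
a $k$-configuration $(p^i,\rho^i)$ which is balanced for the span of the maps $\phi^\alpha(\epsilon x)$.
The configuration $(\epsilon p^i,\rho^i)$ in $\cO$ is then $\cH^+_g$-balanced,
and Theorem~\ref{glue_thm} applies.
\end{pf}

\begin{pf}[Proof of Theorem~\ref{main_thm}]
By Lemma~\ref{count_lmm} below,
$$\dim\cP_{2m-2}\ge\tfrac13m(2m-1)(4m+5)\ge b^+.$$
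By Proposition~\ref{generic_prp}, the hypothesis of Theorem~\ref{jet_thm} thus holds,
at any prescribed point $x_0$, for an open dense set of metrics.
\end{pf}

\begin{pf}[Proof of Corollary~\ref{main_crl}]
Let $s=(\frac38b^+)^{1/3}$ and $m=\lceil s\rceil$. Then
$$3b^+\le8m^3\le m(2m-1)(4m+5).$$
Since $b^+\ge1$,
$$m^2(m+7)\le(s+1)^2(s+8)=s^3+10s^2+17s+8\le\tfrac38b^++26(b^+)^{2/3}.$$
The existence statement and the upper bound now follow from Theorem~\ref{main_thm}.
The lower bound follows from \eqref{dim_e} and the theorem of Freed and Uhlenbeck quoted after it.
\end{pf}

\section{Appendix}

\subsection{A Dimension Count}

\begin{lmm}\label{count_lmm}
For every $n\ge0$, $\dim\cP_n\ge\frac16(n+1)(n+2)(2n+9)$.
\end{lmm}

\begin{pf}
The self-dual forms with homogeneous coefficients of degree $j$ form a space of dimension
$3\binom{j+3}{3}$.
The operator $d$ maps it into the space of closed three-forms with homogeneous coefficients of
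degree $j-1$.
The latter has dimension $4\binom{j+2}{3}-\binom{j+1}{3}$, since $d$ maps three-forms onto four-forms.
Thus the kernel has dimension at least
$$3\binom{j+3}{3}-4\binom{j+2}{3}+\binom{j+1}{3}=(j+1)(j+3).$$
The claim follows by summing over $0\le j\le n$.
\end{pf}

\subsection{Jets of Harmonic Forms for Generic Metrics}

Fix $x_0\in X$ and $n\ge0$.
Let $J^n$ be the space of $n$-jets of two-forms at $x_0$, and let $j^n\phi\in J^n$ be the jet of $\phi$.
Given a metric $g$, we write $\Omega^-$ for the space of anti-self-dual two-forms,
$\cH^-_g$ for its subspace of harmonic forms, and $d^-a$ for the anti-self-dual part of $da$.

\begin{lmm}\label{runge_lmm}
Let $U$ be a nonempty open subset of $X-\{x_0\}$, and let
$$S=\big\{j^n(da):a\in\Omega^1(X),\ \mathrm{supp}\,(d^-a)\subset U\big\}\subset J^n.$$
Then $\dim S\ge\dim\cP_n$.
\end{lmm}

\begin{pf}
(1) Let $\ell$ be a nonzero linear functional on $J^n$ that vanishes on $S$.
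We view it as a functional on two-forms.
We first show that there is a distribution $\psi$ on $\Omega^-$, supported at $x_0$, such that
\begin{equation}\label{dual_e}
\ell(da)=\psi(d^-a)\qquad\forall\,a\in\Omega^1(X).
\end{equation}
Let $G$ be the Green operator of the Hodge Laplacian, and put $a_\eta=2d^*G\eta$ for $\eta\in\Omega^-$.
The Laplacian equals $2d^-d^*$ on $\Omega^-$.
Thus $d^-a_\eta=\eta$ whenever $\eta\perp\cH^-_g$.
Define $\psi_0(\eta)=\ell(da_\eta)$.
If $\eta=d^-a$, then $d(a-a_\eta)$ is exact and self-dual, and so it is zero.
Hence $\psi_0$ satisfies \eqref{dual_e}.

Since $\ell|_S=0$, the distribution $\psi_0$ vanishes on all $\eta$ that are supported in $U$ and
orthogonal to $\cH^-_g$.
Thus there is $h\in\cH^-_g$ such that $\psi=\psi_0-\langle h,\cdot\rangle_{L^2}$ vanishes on $U$.
This $\psi$ still satisfies \eqref{dual_e}.
It follows that $d^*\psi=0$ on $X-\{x_0\}$, so that $\psi$ is a smooth harmonic form there.
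A harmonic form on a connected manifold that vanishes on a nonempty open set is zero \cite{Aro}.
Therefore $\psi$ is supported at $x_0$.

(2) Use normal coordinates at $x_0$, and mark Euclidean operators with the subscript $0$.
Polynomial forms are regarded as forms on $X$ after being cut off away from $x_0$.
Let $j\le n$ be the order of $\ell$, that is, the least integer such that $\ell$ depends only on $j$-jets.
We claim that $\psi$ also depends only on $j$-jets.

Suppose instead that $\psi$ has order $j'>j$.
Let $\eta_0$ be any Euclidean anti-self-dual form with homogeneous coefficients of degree $j'$.
The Euclidean Laplacian $2d_0^-d_0^*$ is surjective on polynomials.
Thus $\eta_0=d_0^-a$ for a one-form $a$ with homogeneous coefficients of degree $j'+1$.
The coefficients of $da$ have degree $j'>j$, and so $\psi(d^-a)=\ell(da)=0$.
The lowest-order term of $d^-a$ is $\eta_0$.
Since $\eta_0$ is arbitrary, $\psi$ vanishes on all forms with zero $(j'-1)$-jet.
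This contradicts the definition of $j'$.

(3) Let $\phi\in\cP_n$ be homogeneous of degree $j$, and write $\phi=da$ near $x_0$.
Since $\phi$ is self-dual for the Euclidean metric, the $j$-jet of $d^-a$ vanishes.
By \eqref{dual_e} and (2), $\ell(\phi)=0$.

Write $J^n=\bigoplus_{j\le n}J_j$, where $J_j$ consists of the forms with homogeneous coefficients
of degree $j$.
Filter the annihilator $S^\perp$ of $S$ by order.
We have shown that its $j$th graded piece embeds in the annihilator of $\cP_n\cap J_j$ in $J_j^*$.
Since $\cP_n$ is the direct sum of the spaces $\cP_n\cap J_j$,
it follows that $\dim S^\perp\le\dim J^n-\dim\cP_n$.
\end{pf}

\begin{prp}\label{generic_prp}
If $b^+\le\dim\cP_n$, the set of metrics $g$ for which $j^n\colon\cH^+_g\lra J^n$ is injective
is open and dense.
\end{prp}

\begin{pf}
The spaces $\cH_g^+$ have constant dimension.
By elliptic theory, they vary continuously with $g$ in the $C^\infty$-topology.
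This gives openness.

Given a nonempty open set of metrics, choose $g$ in it so that the rank $q$ of $j^n|_{\cH^+_g}$ is maximal.
Suppose $q<b^+$.
Choose $\phi_1,\ldots,\phi_q\in\cH^+_g$ with linearly independent jets,
and a nonzero $\phi_0\in\cH^+_g$ with $j^n\phi_0=0$.
Let $U\subset X-\{x_0\}$ be a nonempty open set on which $\phi_0$ has no zeros.
By Lemma~\ref{runge_lmm}, there is a one-form $a$ such that $d^-a$ is supported in $U$ and
$$j^n(da)\notin\mathrm{Span}\{j^n\phi_1,\ldots,j^n\phi_q\}.$$

Let $\varphi_t=\phi_0+t\,da$, and let $\varphi_t^+$ be its self-dual part with respect to $g$.
For small $t$, the form $\varphi_t^+$ has no zeros on the support of $d^-a$.
Define a smooth bundle map
$$\mu_t\colon\Lambda^+_g\lra\Lambda^-_g,\qquad
\mu_t(\omega)=\frac{\langle\omega,\varphi_t^+\rangle}{|\varphi_t^+|^2}\,t\,d^-a,$$
extended by zero outside this support.
For small $t$, the graph of $\mu_t$ is a rank-three subbundle of $\Lambda^2$ on which the wedge product
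is positive definite.
It is therefore the bundle of self-dual forms of a unique metric $g_t$ with the same volume form as $g$;
see \cite[Section~1.1]{DK}.
Moreover, $g_t\to g$ as $t\to0$.

The closed form $\varphi_t$ is a section of this graph, and so $\varphi_t\in\cH^+_{g_t}$.
Its jet is $t\,j^n(da)$.
The space $\cH^+_{g_t}$ also contains forms that converge to $\phi_1,\ldots,\phi_q$ as $t\to0$.
Thus $j^n|_{\cH^+_{g_t}}$ has rank at least $q+1$ for small $t\ne0$.
This contradicts the choice of $g$. Hence $q=b^+$, which proves density.
\end{pf}

\end{document}
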